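\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}

\title{The cohomology of non-congruence subgroups of $SL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a totally complex number field of degree $2d$, let $N\geq 3$, and let $\Gamma$ be a subgroup of finite index in $SL_N(\OO_F)$. We prove that $\Gamma$ has the same complex cohomology as its congruence closure in all degrees below $dN(N-1)/2$ if $N\leq 7$, and in all degrees below $3dN^2/8$ if $N\geq 8$. The first range also holds whenever the index of $\Gamma$ in its closure has no prime factor $p\leq N/4$, and it is optimal if $F$ contains a CM field. The ranges known before were linear in $N$. The proof uses Fourier coefficients of automorphic forms on the metaplectic covers of $SL_N$.
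\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Most of what is known about the cohomology of arithmetic groups concerns congruence subgroups, because these are the groups described by automorphic forms on adelic groups. Let $F$ be a number field with ring of integers $\OO$, and let $N\geq 3$. Bass, Milnor and Serre \cite{B-M-S} proved that every subgroup of finite index in $SL_N(\OO)$ is a congruence subgroup if $F$ has a real place, and that this is false if $F$ is totally complex. In the second case a subgroup $\Gamma$ of finite index is normal in its congruence closure $\overline{\Gamma}$, the smallest congruence subgroup containing it, and the quotient is cyclic. The restriction map
\begin{equation}\label{eq:res}
H^i(\overline{\Gamma},E)\longrightarrow H^i(\Gamma,E)
\end{equation}
is injective for every finite dimensional complex representation $E$ of $SL_N(F\otimes\R)$. Its cokernel is the part of the cohomology which congruence subgroups do not account for. The problem is to find the first degree in which this cokernel can be nonzero.

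Let $F$ be totally complex of degree $2d$. The stability theorem of Borel \cite{B1} shows that $H^i(\Gamma,\C)$ is independent of $\Gamma$ in a range of degrees which is linear in $N$. Li and Sun \cite{L-Su} sharpened the range for congruence subgroups. Bader and Sauer \cite{Ba-S} treat arbitrary lattices in degrees below the real rank, which here is $d(N-1)$. If the highest weight of $E$ is regular, then both sides of \eqref{eq:res} vanish below the degree
\begin{equation*}
q_0=\tfrac12\,dN(N-1),
\end{equation*}
by the theorem of Saper \cite{S} and of Li and Schwermer \cite{L-Sc}. This is the lowest degree in which a tempered representation has cohomology. For trivial coefficients we know of no earlier result on \eqref{eq:res} beyond the linear range.

We show that the range is in fact quadratic in $N$. Suppose that $\Gamma\neq\overline{\Gamma}$, and let $p$ be the smallest prime dividing $[\overline{\Gamma}:\Gamma]$. We prove that, for every $E$, the map \eqref{eq:res} is an isomorphism for
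\begin{equation}\label{eq:range}
i<\tfrac12\,dN(N-a),\qquad a=\max\bigl(1,\lfloor N/2p\rfloor\bigr)
\end{equation}
(Corollary~\ref{cor:closure}). For $N\geq4$ this includes all $i<3dN^2/8$. If $N<4p$, and in particular if $N\leq 7$, the range is $i<q_0$. For example, a subgroup of finite index in $SL_7(\mathbb{Z}[\sqrt{-1}])$ has the Betti numbers of its congruence closure up to degree $20$, while the real rank is $6$. We also prove that, if $F$ contains a CM field, then \eqref{eq:res} can fail to be surjective in degree $q_0$, for every $N$ and every possible index greater than one (Theorem~\ref{thm:sharp}). For such fields this solves the problem when $N<4p$. When $N\geq 4p$ it determines the first degree within a factor $4/3$, and we do not obtain its exact value.

The link with covering groups is the following. On a sufficiently deep congruence subgroup, a character of $\overline{\Gamma}/\Gamma$ of order $n\geq2$ becomes a Kubota character $\kappa$. Functions which transform by $\kappa$ are genuine functions on the $n$-fold cover $SL_N^{(n)}(\A)$. Hill and Loeffler \cite{H-L} studied cohomology twisted by $\kappa$ from this point of view. Our main result, Theorem~\ref{thm:main}, is a vanishing theorem for it.

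The proof has a topological part and an automorphic part. In the first part we pass from ordinary cohomology to the discrete spectra of the Levi subgroups, by varying the weight in the weighted cohomology of Goresky, Harder and MacPherson \cite{G-H-M}. This is a topological form of the filtration of Franke \cite{F}, and it is close to the arguments of Nair \cite{N} and Saper \cite{S}. In the second part we show that a genuine discrete automorphic representation with regular integral infinitesimal character is not far from being tempered at infinity (Theorem~\ref{thm:discrete}).

The difficulty in the second part is the residual spectrum. For $GL_N$ it was determined by M{\oe}glin and Waldspurger \cite{M-W1} by means of Rankin--Selberg $L$-functions. The theory of these $L$-functions rests on the uniqueness of Whittaker models, which fails on covers. We do not attempt to locate the poles of the Eisenstein series. Instead, we use the archimedean components to force certain Fourier coefficients to vanish, and we transport this vanishing to the unramified places. There it implies that the relevant cuspidal blocks have size divisible by $n$. Blocks of size exactly $n$ are then excluded by the functional equation of the Dedekind zeta function. Our results are unconditional. In particular, we do not use a global Shimura correspondence.

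Section~\ref{sec:prelim} collects what we need about covers, unitary representations and weighted cohomology. In Section~\ref{sec:main} we state the main theorem and reduce it to Theorem~\ref{thm:discrete}, which is proved in Section~\ref{sec:discrete}. In Section~\ref{sec:sharp} we construct classes in degree $q_0$ and state a conjecture. Two lemmas used in Section~\ref{sec:discrete} are proved in Sections~\ref{sec:globallocal} and \ref{sec:local}.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{General Notations}
From now on $F$ is totally complex of degree $2d$. We write $\A$ for its adeles, $\A_f$ for its finite adeles and $\mu_F$ for its group of roots of unity, and we fix a nontrivial character $\psi$ of $F\backslash\A$. At an archimedean place $|z|_v=z\bar z$. Let $G=SL_N$, $G_\infty=SL_N(\C)^d$ and $K_\infty=SU(N)^d$. In any $SL_k$ we denote by $B=TU$ the upper triangular Borel subgroup. Standard parabolic subgroups are indexed by compositions of $k$, and $U_P$ is the unipotent radical of $P$. If $L$ is the Levi part of $P$, then $A_P=A_L$ is the group of elements of $L_\infty$ which are positive real scalars in each block, the same at all archimedean places. Put
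\begin{equation*}
a_n(k)=\max\bigl(1,\lfloor k/2n\rfloor\bigr).
\end{equation*}

\subsection{Global Covers and Kubota Characters}\label{sec:cover}
Let $n\geq2$ divide $|\mu_F|$. We denote by $SL_k^{(n)}(\A)$ the central extension of $SL_k(\A)$ by $\mu_n$ defined by the $n$-th order Hilbert symbols \cite{Ma, K-P}. It splits uniquely over $SL_k(F)$, over $SL_k(\C)^d$, and over the adelic points of unipotent subgroups, and the latter generate it. Its restriction to a diagonal block $SL_j(\A)$ is $SL_j^{(n)}(\A)$, and the preimages of disjoint blocks of this kind commute \cite{B-L-S}. A function or a representation is \emph{genuine} if $\mu_n$ acts on it by a faithful character $\epsilon$.

Let $K\subset G(\A_f)$ be a compact open subgroup with a continuous splitting, and let $\Gamma=G(F)\cap K$. An element of $\Gamma$ has two lifts, one as an element of $G(F)$ and one as an element of $G_\infty K$. Applying $\epsilon$ to their ratio gives a character $\kappa$ of $\Gamma$, which we call a \emph{Kubota character of order $n$}. It still has order $n$ on every congruence subgroup of $\Gamma$. Its inverse, its conjugates under $G(F)$, and its restrictions to the diagonal blocks $SL_k$ with $k\geq2$ are again Kubota characters of order $n$. By strong approximation, functions on $G_\infty$ which transform on the left by $\kappa$ are the same as genuine right $K$-invariant functions on $G(F)\backslash SL_N^{(n)}(\A)$.

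Let $N\geq3$. Let $\Gamma(\mathfrak q)$ be the principal congruence subgroup of level $\mathfrak q$, and let $E(\mathfrak q)$ be the normal subgroup of $SL_N(\OO)$ generated by the elementary matrices in $\Gamma(\mathfrak q)$. We use the solution of the congruence subgroup problem \cite{B-M-S, Ma} in the following form.
\begin{enumerate}[label=(C)]
\item Every subgroup of finite index in $SL_N(\OO)$ contains some $E(\mathfrak q)$ with $\mathfrak q\neq0$. The group $\Gamma(\mathfrak q)/E(\mathfrak q)$ is central in $SL_N(\OO)/E(\mathfrak q)$. If $\mathfrak q$ is sufficiently divisible, then it is isomorphic to $\mu_F$, and its characters of order $n\geq2$ are Kubota characters of order $n$.
\end{enumerate}

\subsection{Unitary Representations of $SL_k(\C)$}\label{sec:unitary}
An infinitesimal character of $SL_k(\C)$ is given by a pair $(\lambda,\lambda')$ of vectors in $\C^k$, each with sum zero and each taken up to permutation. It is \emph{regular integral} if $\lambda_i-\lambda_j$ and $\lambda'_i-\lambda'_j$ are nonzero integers for $i\neq j$. Let $\pi$ be an irreducible unitary representation with such an infinitesimal character. By a theorem of Enright \cite{E}, $\pi$ is unitarily induced from a unitary character of a standard parabolic subgroup $P$. If $P$ corresponds to $(m_1,\dots,m_r)$, we say that $\pi$ has \emph{type} $(m_1,\dots,m_r)$. We need three properties.
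\begin{enumerate}[label=(U\arabic*)]
\item For finite dimensional $E$, the relative Lie algebra cohomology of $\pi\otimes E$ vanishes in degrees below $\frac12(k^2-\sum m_j^2)$ \cite{E}.
\item The real exponents in the Langlands data of $\pi$ are the numbers $\frac{m_j-1}{2},\frac{m_j-3}{2},\dots,\frac{1-m_j}{2}$ for $1\leq j\leq r$. If $\pi$ is a constituent of a representation induced from $\sigma\otimes\prod_i|\det_i|^{e_i}$, with $\sigma$ tempered, $e_i$ real and $\sum k_ie_i=0$, where the $k_i$ are the sizes of the blocks, then these exponents lie between $\min e_i$ and $\max e_i$ \cite[Ch.~IV, \S4]{B-W}.
\item Let $\theta$ be a unitary character of $U(\C)$ which is nontrivial on $j$ consecutive simple root subgroups. If the smooth vectors of $\pi$ carry a nonzero continuous $(U,\theta)$-equivariant functional, then $j<r$.
\end{enumerate}
Property (U3) follows from Bruhat theory. Indeed, $\theta$ must be trivial on $U\cap w^{-1}Pw$ for some permutation $w$, and then $w$ sends $j+1$ consecutive indices into distinct blocks. In particular, a generic $\pi$ has type $(1,\dots,1)$ and is a unitary principal series.

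\subsection{Fourier Coefficients and Exponents}\label{sec:fourier}
Our reference for automorphic forms on covers is \cite{M-W2}. By a \emph{discrete representation} we mean the space of smooth vectors in an irreducible subrepresentation of $L^2(SL_k(F)\backslash SL_k^{(n)}(\A))$.

Let $U_j\subset SL_k$ be the subgroup of $U$ whose entries above the diagonal lie in the last $j$ columns. Let $\psi_j(u)$ be $\psi$ applied to the sum of the last $j$ superdiagonal entries of $u$, and put
\begin{equation*}
\Lambda_j(\varphi)=\int\limits_{U_j(F)\backslash U_j(\A)}\varphi(u)\,\psi_j^{-1}(u)\,du .
\end{equation*}
Suppose that $\Lambda_j$ is nonzero on a representation. Expand it along the remaining columns one at a time, from right to left, and conjugate each nontrivial character into standard position by a rational matrix. This produces a nonzero Fourier coefficient with respect to $(U,\theta)$, for some character $\theta$ extending $\psi_j$. For a cusp form the trivial character never occurs in this process, so cusp forms are generic. The same holds for cusp forms on a Levi subgroup, by restriction to its derived group.

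Let $P$ correspond to $(k_1,\dots,k_c)$. The normalized constant term $\delta_P^{-1/2}\varphi_P$ of an automorphic form is a finite sum of generalized eigenfunctions of $A_P$. Write the absolute value of an eigencharacter as $\prod_i|\det_i|^{e_i}$ with $\sum k_ie_i=0$. We call $((k_1,e_1),\dots,(k_c,e_c))$ an \emph{exponent} of $\varphi$ along $P$. By the criterion of Langlands \cite[I.4.11]{M-W2}, $\varphi$ is square integrable if and only if the exponents of the cuspidal components of all its constant terms satisfy
\begin{equation}\label{eq:L2}
k_1e_1+\dots+k_ie_i<0,\qquad 1\leq i<c.
\end{equation}
Suppose that the constant term of a discrete representation $\pi$ along $P$ is cuspidal and has the above exponent. Then $\pi$ embeds in the representation induced from $\sigma\otimes\prod_i|\det_i|^{e_i}$, where $\sigma$ is an irreducible unitary cuspidal representation of the cover of $L(\A)$. If $\pi$ has regular integral infinitesimal character, then so has $\sigma$ on each block. Since $\sigma$ is generic, (U3) shows that $\sigma_v$ is then a unitary principal series for all $v\mid\infty$.

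\subsection{Weighted Cohomology}\label{sec:weighted}
Let $L$ be $G$ or the Levi quotient of a parabolic subgroup of $G$, regarded as a group over $\Q$. Let $\Gamma$ be a neat arithmetic subgroup of $L$, let $E$ be an algebraic representation of $L$ over $\C$, and let $Y=\Gamma\backslash L_\infty/K_LA_L$, where $K_L$ is maximal compact. Let $\fa^L$ be the Lie algebra of the diagonal $\Q$-split torus of the derived group of $L$. For a simple root $\alpha$ let $\varpi_\alpha\in\fa^L$ be the fundamental coweight, and let $\rho$ be half the sum of the positive roots, with multiplicities. For $t,t'\in(\fa^L)^*$ we write $t'\leq t$ if $\langle t-t',\varpi_\alpha\rangle\geq0$ for all $\alpha$. We identify each parabolic subgroup $P$ of $L$ with a standard one by conjugation, and we let $\fa_P^L=\mathrm{Lie}(A_P)\cap\fa^L$. We write $\Gamma_P$ for the image of $\Gamma\cap P$ in the Levi quotient of $P$, and $\fu_P$ for the real Lie algebra of the unipotent radical.

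The reductive Borel--Serre compactification of $Y$ has a stratum $Y_P$ for each $\Gamma$-conjugacy class of parabolic subgroups. In \cite{G-H-M} it is equipped with the complex of fine sheaves of special differential forms. The stalk of this complex at a point of $Y_P$ consists of the germs of forms on $Y_P$ with values in the Koszul complex $C^\bullet(\fu_P,E)$. For $t\in(\fa^L)^*$, the weighted complex $\WW_t$ is the subcomplex of fine sheaves whose stalk retains those weights $\chi$ of $\fa^L_P$ in $C^\bullet(\fu_P,E)$ for which
\begin{equation}\label{eq:weights}
\langle\chi+\rho+t,\varpi_\alpha\rangle\geq0\qquad\text{whenever }\varpi_\alpha\in\fa_P^L .
\end{equation}
We denote its cohomology by $W_tH^i(\Gamma,E)$. The following two facts hold whether or not $\Gamma$ is a congruence subgroup.
\begin{enumerate}[label=(W\arabic*)]
\item If all $\langle t,\varpi_\alpha\rangle$ are large, then $W_tH^i(\Gamma,E)=H^i(\Gamma,E)$ \cite{G-H-M}.
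\item Let $D\geq0$ be a smooth function on $Y$ with bounded gradient, which differs by a bounded amount from the distance to a base point. Then $W_0H^i(\Gamma,E)$ is the cohomology of the complex of smooth $E$-valued forms $\omega$ such that $(1+D)^{-M}\omega$ and $(1+D)^{-M}d\omega$ are square integrable for some $M$.
\end{enumerate}
Fact (W2) is the theorem of Nair \cite{N} at the middle weight. For the passage between forms and relative Lie algebra cochains, see \cite{B2} and \cite[\S2]{F}.

If $\kappa$ is a character of $\Gamma$ of finite order, we define $W_tH^i(\Gamma,E\otimes\kappa)$ as the $\kappa^{-1}$-isotypic part of $W_tH^i(\ker\kappa,E)$. Then (W1) and (W2) hold for $E\otimes\kappa$. Whenever we use $\kappa$ as a character of $\Gamma_P$, it is understood that $\kappa$ is trivial on $\Gamma\cap U_P$.

\section{Main Theorem}\label{sec:main}

\subsection{Statement of the Results}

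\begin{theorem}\label{thm:main}
Let $N\geq2$, let $\Gamma$ be a congruence subgroup of $SL_N(F)$, and let $\kappa$ be a Kubota character of $\Gamma$ of order $n\geq2$. For every finite dimensional complex representation $E$ of $G_\infty$,
\begin{equation*}
H^i(\Gamma,E\otimes\kappa)=0\qquad\text{for}\quad i<\tfrac12\,dN\bigl(N-a_n(N)\bigr).
\end{equation*}
In particular, if $N<4n$, then this group vanishes for all $i<q_0$.
\end{theorem}

\begin{corollary}\label{cor:closure}
Let $N\geq3$, let $\Gamma$ be a non-congruence subgroup of finite index in $SL_N(\OO)$, and let $p$ be the smallest prime dividing $[\overline{\Gamma}:\Gamma]$. Then \eqref{eq:res} is an isomorphism in the range \eqref{eq:range}.
\end{corollary}
\begin{proof}
Choose $\mathfrak q$ so divisible that (C) applies, $E(\mathfrak q)\subset\Gamma$ and $\overline{\Gamma}=\Gamma\,\Gamma(\mathfrak q)$. Then $\Gamma$ is normal in $\overline{\Gamma}$, and $\overline{\Gamma}/\Gamma$ is a quotient of $\Gamma(\mathfrak q)/E(\mathfrak q)$. Hence $H^i(\Gamma,E)$ is the direct sum of the groups $H^i(\overline{\Gamma},E\otimes\kappa)$ over the characters $\kappa$ of $\overline{\Gamma}/\Gamma$. A nontrivial $\kappa$ restricts to a Kubota character of $\Gamma(\mathfrak q)$ of some order $n\geq p$. Restriction to a subgroup of finite index is injective on complex cohomology, and $a_n(N)\leq a_p(N)$. So the summands with $\kappa\neq1$ vanish by Theorem~\ref{thm:main}.
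\end{proof}

In this section we deduce Theorem~\ref{thm:main} from the following statement.

\begin{theorem}\label{thm:discrete}
Let $n\geq2$ and $k\geq2$. Let $\pi$ be a genuine discrete representation of $SL_k^{(n)}(\A)$ whose infinitesimal character is regular integral at every archimedean place. If $v\mid\infty$ and $\pi_v$ has type $(m_1,\dots,m_r)$, then $m_j\leq a_n(k)$ for all $j$.
\end{theorem}

\subsection{Reduction to the Middle Weight}
Let $L$, $\Gamma$ and $\kappa$ be as in Section~\ref{sec:weighted}. Let $E$ be irreducible, and let $\Lambda$ be the dominant representative of its infinitesimal character. By Kostant's theorem, $H^\bullet(\fu_P,E)$ is the sum of irreducible representations $E_w$ of the Levi quotient, indexed by the minimal coset representatives $w\in W^P$ in the absolute Weyl group. The summand $E_w$ has infinitesimal character $w\Lambda$. It lies in degree $\ell(w)$, which is the number of absolute roots of $\fu_P$ whose coroots are negative on $w\Lambda$. Let $\nu_w$ be the restriction of $-w\Lambda$ to $\fa_P^L$. We extend it to $\fa^L$ by zero on the coroots of the Levi part of $P$.

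\begin{proposition}\label{prop:walls}
Let $t$ be strictly dominant, and suppose that $W_tH^i(\Gamma,E\otimes\kappa)\neq0$. Then there are a parabolic subgroup $P$ of $L$, possibly $L$ itself, and $w\in W^P$, such that $\nu_w$ is dominant, $\nu_w\leq t$, and
\begin{equation*}
W_0H^{i-\ell(w)}(\Gamma_P,E_w\otimes\kappa)\neq0 .
\end{equation*}
\end{proposition}
\begin{proof}
We use induction on $\dim\fa^L$. If $W_0H^i(\Gamma,E\otimes\kappa)\neq0$, take $P=L$ and $w=1$. This covers the case $\fa^L=0$. Assume from now on that this group is zero.

As $\tau$ goes from $0$ to $1$, the complexes $\WW_{\tau t}$ increase, and they jump at finitely many values $\tau>0$. At each jump, insert the complexes with parameter $\tau t-\varepsilon\sum_{\beta\in I}\beta$, where $\varepsilon>0$ is small and the set $I$ of simple roots decreases one element at a time. We get a finite filtration from $\WW_0$ to $\WW_t$. In each step the larger complex is $\WW_{t'}$, with $t'\leq t$ strictly dominant, and the smaller one is obtained from it by making \eqref{eq:weights} strict for a single root $\alpha$. We carry this out for $\ker\kappa$ and take isotypic parts. One of the successive quotients has nonzero cohomology in degree $i$.

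This quotient is supported on the closures of the strata of the maximal parabolic subgroups $Q$ with $\fa_Q^L=\R\varpi_\alpha$. Let $M$ be the Levi quotient of $Q$. Let $C^\bullet$ be the part of $C^\bullet(\fu_Q,E)$ on which $\langle\chi+\rho+t',\varpi_\alpha\rangle=0$, and let $t''$ be the restriction of $t'$ to $\fa^M$. For $P\subset Q$ we have $C^\bullet(\fu_P,E)=C^\bullet(\fu_P/\fu_Q,C^\bullet(\fu_Q,E))$. For $\beta\neq\alpha$, the coweight $\varpi_\beta$ differs from the corresponding fundamental coweight of $M$ by a multiple of $\varpi_\alpha$, and $\rho$ restricts to the $\rho$ of $M$. So the remaining conditions \eqref{eq:weights} on $C^\bullet(\fu_P/\fu_Q,C^\bullet)$ are exactly those which define $\WW_{t''}$ for $M$. Thus the quotient is the sum over $Q$ of the direct images of these weighted complexes with coefficients in $C^\bullet$.

Since $M$ is reductive, $C^\bullet$ is the direct sum of its cohomology and a contractible complex of representations of $M$. Hence, for some $Q$ and some $w_1\in W^Q$ with $\langle w_1\Lambda+t',\varpi_\alpha\rangle=0$,
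\begin{equation*}
W_{t''}H^{i-\ell(w_1)}(\Gamma_Q,E_{w_1}\otimes\kappa)\neq0 .
\end{equation*}
The parameter $t''$ is strictly dominant for $M$. The induction hypothesis gives a parabolic subgroup of $M$, with preimage $P\subset Q$, and a representative $w_2$. Then $w=w_2w_1$ lies in $W^P$, and $\ell(w)=\ell(w_1)+\ell(w_2)$. The functionals $\nu_w$ and $t'$ agree on $\varpi_\alpha$, and $\nu_w$ restricts to $\nu_{w_2}\leq t''$ on $\fa^M$. Therefore
\begin{equation*}
\nu_w=t'-\sum_{\beta\neq\alpha}c_\beta\,\beta,\qquad c_\beta\geq0 .
\end{equation*}
This gives $\nu_w\leq t$ and $\langle\nu_w,\alpha^\vee\rangle\geq\langle t',\alpha^\vee\rangle>0$. For $\beta\neq\alpha$ we have $\langle\nu_w,\beta^\vee\rangle=\langle\nu_{w_2},\beta^\vee\rangle\geq0$.
\end{proof}

\subsection{Cohomology at the Middle Weight}
Now let $\Gamma\subset G(F)$ be a neat congruence subgroup with a Kubota character $\kappa$ of order $n$. Let $P$ be a parabolic subgroup of $G$, possibly $G$ itself, whose Levi quotient $L$ has blocks of sizes $N_1,\dots,N_c$. Write $L_\infty=L^1\times A_L$, where $L^1$ is the common kernel of the characters $\prod_{v\mid\infty}|\det_i|_v$.

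\begin{proposition}\label{prop:middle}
Let $E'$ be an irreducible algebraic representation of $L$, and suppose that $W_0H^j(\Gamma_P,E'\otimes\kappa)\neq0$. Then the restriction of $E'$ to $L^1$ has the infinitesimal character of an irreducible unitary representation, and
\begin{equation*}
j\geq\tfrac12\,d\Bigl(\sum_iN_i^2-a_n(N)N\Bigr).
\end{equation*}
\end{proposition}
\begin{proof}
First we show that $0$ is in the spectrum of the Laplacian on square integrable $j$-forms with values in $E'\otimes\kappa$. If not, there is $C>0$ such that
\begin{equation*}
\|d\omega\|^2+\|d^*\omega\|^2\geq C\|\omega\|^2
\end{equation*}
for all smooth compactly supported $j$-forms $\omega$. Fix $M$, and put $h=(R+D)^{-M}$. The operator $h\circ d\circ h^{-1}$ differs from $d$ by a bounded operator of norm $O(M/R)$. For large $R$ it therefore satisfies the same estimate with a smaller positive constant. The manifold is complete, so by the usual Hilbert space argument every closed $j$-form $\omega$ with $h\omega\in L^2$ has a primitive $\eta$ with $h\eta\in L^2$. If $\omega$ is smooth, then so is the primitive of least norm. As $M$ is arbitrary, this contradicts (W2).

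Next we argue as in Borel and Casselman \cite{B-C}. By the spectral decomposition \cite{L}, the relevant isotypic part of the $L^2$ space of $L^1$ is a sum of direct integrals of representations $\mathrm{Ind}(\pi'\otimes e^{\sqrt{-1}\nu})$. Here $\pi'$ runs over the discrete spectra, twisted by $\kappa^{\pm1}$, of the Levi quotients $L'$ of parabolic subgroups $P'\subset P$. By Kuga's lemma, the Laplacian acts on the $j$-forms attached to such a representation by a scalar $c(\pi')+|\nu|^2$ with $c(\pi')\geq0$. The numbers $c(\pi')$ which occur have no finite accumulation point \cite{B-G}. Hence one of them is zero. For this $\pi'$, the representation $\mathrm{Ind}(\pi')\otimes E'$ has nonzero relative Lie algebra cohomology in degree $j$ \cite[Ch.~II, \S3]{B-W}. In particular $E'$ and the dual of $\mathrm{Ind}(\pi')$ have the same infinitesimal character on $L^1$. This proves the first assertion, and it shows that $\pi'$ is regular integral on each block.

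After conjugating by $G(F)$, we may assume that $P'$ is standard. The product of the intersections of $\Gamma$ with the center of $L'$ and with its blocks $SL_k$ has finite index in $\Gamma_{P'}$. By Fubini's theorem, the component of $\pi'$ on a block with $k\geq2$ occurs discretely in the $L^2$ space of $SL_k(\C)^d$ twisted by a Kubota character of order $n$. So it is the archimedean part of a genuine discrete representation of $SL_k^{(n)}(\A)$, and Theorem~\ref{thm:discrete} applies to it. By induction in stages, the component of $\mathrm{Ind}(\pi')$ on each factor $SL_{N_i}(\C)$ of $L_\infty$ has a type whose parts are at most $a_n(N)$. The sum of the squares of these parts is at most $a_n(N)N_i$. The bound on $j$ now follows from (U1) and the K\"unneth formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $E$ is irreducible and, after passing to a smaller congruence subgroup, that $\Gamma$ is neat. Suppose that $H^i(\Gamma,E\otimes\kappa)\neq0$. By (W1) and Proposition~\ref{prop:walls}, there are $P$ and $w\in W^P$, with $\nu_w$ dominant, such that Proposition~\ref{prop:middle} applies to $E'=E_w$ and $j=i-\ell(w)$. We claim that
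\begin{equation}\label{eq:length}
\ell(w)\geq\tfrac12\,d\Bigl(N^2-\sum_iN_i^2\Bigr).
\end{equation}
Adding the bound on $j$ then gives $i\geq\frac12dN(N-a_n(N))$, as required.

To prove \eqref{eq:length} we pair the roots, as in \cite{S, L-Sc}. Write $w\Lambda=(\lambda^v,\lambda'^v)_{v\mid\infty}$, with $\lambda^v,\lambda'^v\in\R^N$. There is a unique character $\prod_b\prod_{v\mid\infty}|\det_b|_v^{y_b}$ of $L_\infty$, where $b$ runs over the blocks, whose product with $E_w$ is trivial on $A_L$. Regard $y$ as a vector in $\R^N$ which is constant on the blocks and has sum zero. It is a positive multiple of $\nu_w$, so $y_1\geq\dots\geq y_N$. By Proposition~\ref{prop:middle}, $(\lambda^v+y,\lambda'^v+y)_v$ is the infinitesimal character of a unitary representation of $L_\infty$. Such a representation is its own Hermitian dual. Hence for each $v$ there is a permutation $\sigma$ preserving the blocks such that
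\begin{equation*}
\lambda^v_k+\lambda'^v_{\sigma(k)}=-2y_k,\qquad1\leq k\leq N .
\end{equation*}
If $k<l$ lie in different blocks, then
\begin{equation*}
(\lambda^v_k-\lambda^v_l)+(\lambda'^v_{\sigma(k)}-\lambda'^v_{\sigma(l)})=-2(y_k-y_l)\leq0 .
\end{equation*}
Both terms on the left are nonzero, so at least one is negative. We have divided the $d(N^2-\sum N_i^2)$ absolute roots of $\fu_P$ into pairs, each of which contributes at least one to $\ell(w)$. This proves \eqref{eq:length}. \qed

\section{The Genuine Discrete Spectrum}\label{sec:discrete}

In this section we prove Theorem~\ref{thm:discrete}. Most of the work concerns representations which come from a maximal parabolic subgroup.

\begin{proposition}\label{prop:rankone}
Let $\Pi$ be a genuine discrete representation of $SL^{(n)}_{k_1+k_2}(\A)$ with regular integral infinitesimal character. Suppose that its constant term along the parabolic subgroup $(k_1,k_2)$ is cuspidal and has the exponent $((k_1,e_1),(k_2,e_2))$. Then $e_2-e_1=1$ and $k_1=k_2\geq2n$.
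\end{proposition}

\subsection{Divisibility by $n$}
By \eqref{eq:L2} we have $e_1<e_2$. As in Section~\ref{sec:fourier}, $\Pi$ embeds in the representation induced from $\sigma\otimes|\det_1|^{e_1}|\det_2|^{e_2}$, where $\sigma$ is cuspidal and is tempered at infinity. So, for $v\mid\infty$, the component $\Pi_v$ is the Langlands subrepresentation, and its exponents take exactly two values, with multiplicities $k_1$ and $k_2$. By (U2), this forces $\Pi_v$ to have type $(2,\dots,2)$. Thus $k_1=k_2$, which we call $k$, the type has $k$ parts, and $(e_1,e_2)=(-\frac12,\frac12)$.

If $k=1$, then $\Pi$ is trivial at infinity. Since $F$ is dense in $\A_f$, its functions are left invariant under the adelic upper and lower unipotent groups. These generate the cover, so $\Pi$ is not genuine. Hence $k\geq2$.

By (U3) and Section~\ref{sec:fourier}, the functional $\Lambda_k$ vanishes on $\Pi$. For a finite place $v$, let $J_j(\Pi_v)$ be the twisted Jacquet module of $\Pi_v$ with respect to $(U_j,\psi_j)$.

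\begin{lemma}\label{lem:globallocal}
Let $k\geq2$, and let $\Pi$ be a discrete representation of $SL_{2k}^{(n)}(\A)$ on which $\Lambda_k$ vanishes. Then $J_k(\Pi_v)=0$ at every finite place $v$.
\end{lemma}

On the other hand, the constant term of $\Pi$ is cuspidal, and hence generic. So each $\Pi_v$ has a nonzero \emph{semi-Whittaker functional of type $(k,k)$}. By this we mean a $(U,\theta)$-equivariant functional, where $\theta$ is trivial on the middle simple root subgroup and nontrivial on all the others.

For a root $\alpha$, let $h_\alpha(x)$ be the standard lift of $\alpha^\vee(x)$ to the cover. The elements $h_\alpha(x^n)$ are central in the cover of $T(F_v)$, and they are multiplicative in $x$ and in $\alpha^\vee$. For a genuine character $\omega$ of the center of this cover, put $\omega_\alpha(x)=\omega(h_\alpha(x^n))$.

\begin{lemma}\label{lem:local}
Let $k\geq2$ and let $v\nmid n$ be a finite place. Let $\Pi_v$ be a genuine irreducible representation of $SL_{2k}^{(n)}(F_v)$ with a nonzero $SL_{2k}(\OO_v)$-fixed vector. Suppose that $\Pi_v$ has a nonzero semi-Whittaker functional of type $(k,k)$, and that $J_k(\Pi_v)=0$. Then $n$ divides $k$. If $k=n$, then every $\omega$ occurring in the normalized Jacquet module of $\Pi_v$ along $U$ satisfies $\omega_\alpha=|\cdot|_v^{-1}$ for all simple roots $\alpha$.
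\end{lemma}

The two lemmas are proved in Sections~\ref{sec:globallocal} and \ref{sec:local}. They show that $n$ divides $k$. It remains to rule out $k=n$.

\subsection{The Case $k=n$}
Assume that $k=n$. Let $I(s)$ be induced from $\sigma\otimes|\det_1|^{s/2}|\det_2|^{-s/2}$, so that $\Pi\subset I(-1)$. Let $M(s)$ be the global intertwining operator on $I(s)$ which exchanges the two blocks, and let $M'(s)$ be the operator in the opposite direction. Their functional equation \cite[Ch.~IV]{M-W2} is $M'(s)M(s)=1$. We compute this product place by place. Let $S$ be a finite set of places, containing the archimedean places and the divisors of $n$, outside which all the data are unramified.

Let $v\notin S$. By Frobenius reciprocity, the inducing representation of $I_v(-1)$ is a quotient of a Jacquet module of $\Pi_v$. It therefore embeds in a principal series whose character $\omega$ is as in Lemma~\ref{lem:local}. The root $\alpha=(i,n+j)$, with $1\leq i,j\leq n$, has height $n+j-i$. Passing from $I_v(-1)$ to $I_v(s)$ multiplies $\omega_\alpha$ by $|\cdot|_v^{n(s+1)}$. So the character attached to $I_v(s)$ satisfies
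\begin{equation*}
\omega_\alpha=|\cdot|_v^{\,ns+i-j}.
\end{equation*}
In the Gindikin--Karpelevich formula for covers \cite{K-P, G}, a root with $\omega_\alpha=|\cdot|_v^x$ contributes the factor $\zeta_v(x)/\zeta_v(1+x)$. For $M'(s)$ the characters $\omega_\alpha$ are inverted. Thus, on a vector which is spherical outside $S$, these places contribute to $M'(s)M(s)$ the meromorphic function
\begin{equation*}
\prod_{i,j=1}^nZ(ns+i-j),\qquad Z(x)=\frac{\zeta_F^S(x)\,\zeta_F^S(-x)}{\zeta_F^S(1+x)\,\zeta_F^S(1-x)} .
\end{equation*}
By the functional equation of $\zeta_F$, the function $Z(x)$ is $x^{2d}$ times a product of rational functions of $q_v^{-x}$, taken over the finite places of $S$. Here $q_v$ is the size of the residue field.

At a finite place $v\in S$, the matrix coefficients of $M'_v(s)M_v(s)$ are rational functions of $q_v^{-s}$ \cite{Li}.

Let $v\mid\infty$. The cover splits, and $\sigma_v$ is a principal series. For each of the $n^2$ roots $\alpha$ above, write the composite of its inducing character with $\alpha^\vee$ as $z^{b_\alpha}\bar z^{\,b'_\alpha}$. The numbers $b_\alpha$ and $b'_\alpha$ are integers, because $I_v(-1)$ has integral infinitesimal character. By reduction to $SL_2(\C)$, the operator $M'_v(s)M_v(s)$ is a nonzero constant divided by the Plancherel polynomial
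\begin{equation*}
P_v(s)=\prod_\alpha(s+b_\alpha)(s+b'_\alpha).
\end{equation*}

Taking a matrix coefficient of the identity $M'(s)M(s)=1$ at pure tensors, we find
\begin{equation*}
\prod_{v\mid\infty}P_v(s)=R(s)\prod_{i,j=1}^n(ns+i-j)^{2d},
\end{equation*}
where $R(s)$ is a finite product of nonzero rational functions of the $q_v^{-s}$. As $s\to+\infty$ we have $R(s)=CQ^s(1+O(2^{-s}))$, with $C\neq0$ and $Q>0$. The displayed identity shows that $R$ is also a rational function of $s$, so $R$ is constant. Then the right side vanishes at $s=1/n$, whereas all zeros of the left side are integers. This contradiction proves Proposition~\ref{prop:rankone}. \qed

\subsection{Proof of Theorem~\ref{thm:discrete}}
If $\pi$ is cuspidal, then it is generic, and all $m_j=1$ by (U3). Otherwise, let $c\geq2$ be the largest number of blocks of a standard parabolic subgroup along which $\pi$ has a nonzero constant term. All constant terms along parabolic subgroups with $c$ blocks are then cuspidal.

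Among the finitely many exponents of $\pi$ along these subgroups, choose $((k_1,e_1),\dots,(k_c,e_c))$ so that
\begin{equation}\label{eq:height}
\sum_{i<j}k_ik_j(e_i-e_j)
\end{equation}
is as large as possible. We claim that
\begin{equation}\label{eq:ascent}
e_i<e_{i+1}\quad\Longrightarrow\quad e_{i+1}=e_i+1\ \text{ and }\ k_i=k_{i+1}\geq2n .
\end{equation}

Let $Q$ be obtained by merging the blocks $i$ and $i+1$, and let $H=SL_{k_i+k_{i+1}}$ be the merged block. Take $\varphi$ in $\pi$ with the chosen exponent. In $\delta_Q^{-1/2}\varphi_Q$, keep only the generalized eigenfunctions of $A_Q$ whose eigencharacter has the absolute value prescribed by this exponent. Restricting a suitable right translate to $H^{(n)}(\A)$ gives a genuine automorphic form $\varphi'$. Along $(k_i,k_{i+1})$ it has an exponent whose two entries differ by $e_i-e_{i+1}$.

By the choice of $c$, the constant terms of $\varphi'$ along parabolic subgroups with three or more blocks vanish. Let $((k',e'),(k'',e''))$ be any exponent of $\varphi'$. After a common shift of $e'$ and $e''$, it can be substituted for the entries $i$ and $i+1$ of the chosen exponent, and the result is again an exponent of $\pi$. This substitution changes \eqref{eq:height} by
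\begin{equation*}
k'k''(e'-e'')-k_ik_{i+1}(e_i-e_{i+1}).
\end{equation*}
By maximality this number is at most zero, so $e'<e''$. By \eqref{eq:L2}, $\varphi'$ is square integrable. It therefore generates a finite sum of discrete representations. Their infinitesimal characters are regular integral, since they are obtained from that of $\pi$ by selecting coordinates. One of them has the given exponent along $(k_i,k_{i+1})$, and \eqref{eq:ascent} follows from Proposition~\ref{prop:rankone}.

Let $e_-=\min e_i$ and $e_+=\max e_i$. By \eqref{eq:L2}, $e_1<0<e_c$. Let $x\in(e_-,e_+)$ be different from all the $e_i$. If $x>e_1$, the sequence $(e_i)$ crosses $x$ upwards on its way from $e_1$ to $e_+$. If $x<e_c$, it does so on its way from $e_-$ to $e_c$. Thus $[e_-,e_+]$ is covered by the intervals $[e_i,e_{i+1}]$ with $e_i<e_{i+1}$.

By \eqref{eq:ascent} these intervals have length one, so they have at least $e_+-e_-+1$ distinct endpoints. Each endpoint belongs to a block of size at least $2n$. Hence
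\begin{equation*}
e_+-e_-+1\leq k/2n .
\end{equation*}
Finally, $\pi_v$ embeds in a representation induced from $\sigma_v\otimes\prod_i|\det_i|^{e_i}$ with $\sigma_v$ tempered. By (U2), $m_j-1\leq e_+-e_-$. So $m_j\leq k/2n$ for all $j$. \qed

\section{Classes in Degree $q_0$}\label{sec:sharp}

We now show that the vanishing cannot extend to the degree $q_0$. The classes are obtained by Harder's method of Eisenstein cohomology \cite{H}. The hypothesis on $F$ below is automatic if $|\mu_F|>2$.

\begin{theorem}\label{thm:sharp}
Suppose that $F$ contains a CM field. Let $N\geq2$, and let $n\geq2$ divide $|\mu_F|$. Then there are a congruence subgroup $\Gamma\subset SL_N(\OO)$ and a Kubota character $\kappa$ of $\Gamma$ of order $n$ such that $H^{q_0}(\Gamma,\kappa)\neq0$. Consequently $\ker\kappa$ has index $n$ in its congruence closure $\Gamma$, and has a larger Betti number than $\Gamma$ in degree $q_0$.
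\end{theorem}
\begin{proof}
Fix a CM subfield $F_0$ and a CM type of $F_0$. For $v\mid\infty$, identify $F_v$ with $\C$ by the embedding whose restriction belongs to this type. If $u\in\OO^\times$, then $\prod_{v\mid\infty}u_v/\bar u_v$ is a product of conjugates of $x/\bar x$, where $x=N_{F/F_0}u$. So it is a root of unity. It follows that the unitary character
\begin{equation*}
\chi(t)=\delta_B^{-1/2}(t)\prod_{v\mid\infty}\prod_{\alpha>0}\alpha(t_v)
\end{equation*}
of $T_\infty$ has finite order on $T(\OO)$. Extend it trivially over $U_\infty$. Subgroups of finite index in $T(\OO)$ are congruence subgroups \cite{Ch}, and the same is true for $U(\OO)$. Hence there is a principal congruence subgroup $\Gamma$, with a Kubota character $\kappa$ of order $n$, such that $\chi$ and $\kappa$ are trivial on $\Gamma\cap B$.

Let $I(\chi)$ be the space of $K_\infty$-finite vectors in the unitary principal series of $G_\infty$. For $f\in I(\chi)$, form the Eisenstein series
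\begin{equation*}
\sum_{\gamma\in(\Gamma\cap B)\backslash\Gamma}\kappa(\gamma)\,f_\nu(\gamma g),
\end{equation*}
where $f_\nu$ is the standard section and $\nu\in(\fa^G)^*\otimes\C$. Its continuation is holomorphic on the unitary axis \cite{L}. Its value at $\nu=0$ therefore induces a map
\begin{equation*}
H^{q_0}(\mathfrak g,K_\infty;I(\chi))\longrightarrow H^{q_0}(\Gamma,\kappa).
\end{equation*}
The constant term along $B$ of this value is $f+\sum_{w\neq1}f_w$, where $w$ runs over the symmetric group $S_N$ and $f\mapsto f_w$ is an intertwining map to $I(w\chi)$. The characters $w\chi$ are pairwise distinct.

Let $\fu$ be the real Lie algebra of $U_\infty$. The restriction of a class to $H^{q_0}(\Gamma\cap U,\C)=H^{q_0}(\fu,\C)$ is computed from the constant term. By Shapiro's lemma and Kostant's theorem \cite[Ch.~III]{B-W}, the contribution of $I(w\chi)$ lies in the weight space of $T_\infty$ of weight $(w\chi\cdot\delta_B^{1/2})^{-1}$. For $w=1$, this weight space is spanned by the class of the holomorphic volume form of the complex group $U_\infty$, which has dimension $q_0$, and $H^{q_0}(\mathfrak g,K_\infty;I(\chi))$ maps isomorphically onto it. The other terms have different weights and cannot cancel this one. So $H^{q_0}(\Gamma,\kappa)\neq0$.

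The last assertion follows because $\kappa$ has order $n$ on every congruence subgroup of $\Gamma$.
\end{proof}

When $N\geq4n$, Theorems~\ref{thm:main} and \ref{thm:sharp} leave a gap. We expect that the second one gives the true value.

\begin{conjecture}\label{conj}
In Theorem~\ref{thm:main}, the cohomology vanishes for all $i<q_0$, without any restriction on $N$.
\end{conjecture}

By the proof of Theorem~\ref{thm:discrete}, the conjecture would follow if no representation $\Pi$ as in Proposition~\ref{prop:rankone} existed. This is to be expected, because the Shimura lift of such a $\Pi$ would not be unitary at the archimedean places. We have excluded these representations only when $k=n$ or $n\nmid k$.

\section{Proof of Lemma~\ref{lem:globallocal}}\label{sec:globallocal}

The argument is of the kind used by Kazhdan and Patterson \cite[\S II.2]{K-P} to compare the local and global Whittaker functionals of theta representations. Write $\Pi=\Pi_v\otimes\Pi^v$. We prove the following statement by induction on $j$, for $0\leq j\leq k$. Its case $j=k$ is the lemma.
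\begin{enumerate}[label=$(*)$]
\item If $\xi\in\Pi_v$ has nonzero image in $J_j(\Pi_v)$, then $\Lambda_j(\xi\otimes\xi')\neq0$ for some $\xi'\in\Pi^v$.
\end{enumerate}

The functional $\Lambda_0$ is evaluation at the identity. If it kills $\xi\otimes\Pi^v$, then every function in $\xi\otimes\Pi^v$ vanishes on the product of $SL_{2k}(F)$ with the cover of the adelic points away from $v$. This set is dense by weak approximation, so $\xi=0$.

Assume $(*)$ for some $j<k$, and put $m=2k-j-1\geq2$. We have $U_{j+1}=V\ltimes U_j$, where $V$ is the group of column vectors of length $m$ placed in column $m+1$. Both $V$ and the upper left block $SL_m$ normalize $U_j$ and fix $\psi_j$. Fourier expansion along $V(F)\backslash V(\A)$ gives
\begin{equation*}
\Lambda_j=\sum_{\eta\in F^m}\Lambda_{j,\eta},
\end{equation*}
where the row vector $\eta$ corresponds to the character $x\mapsto\psi(\eta x)$. For $\eta_0=(0,\dots,0,1)$ we have $\Lambda_{j,\eta_0}=\Lambda_{j+1}$. If $\eta=\eta_0\gamma$ with $\gamma\in SL_m(F)$, then $\Lambda_{j,\eta}=\Lambda_{j+1}\circ\Pi(\gamma)$.

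Let $\xi$ have nonzero image in $J_{j+1}(\Pi_v)$. For a row vector $\eta$ with $\eta_m\neq0$, let $\gamma_\eta\in SL_m$ be obtained from the identity matrix by replacing the last row by $\eta$ and dividing the first row by $\eta_m$. Choose a compact open neighborhood $\Omega$ of $\eta_0$ in $F_v^m$ so small that, for all $\eta\in\Omega$, we have $\eta_m\neq0$ and some lift of $\gamma_\eta$ fixes $\xi$.

Let $\xi_\Omega$ be the convolution of $\xi$ with the function on $V(F_v)$ whose Fourier transform is the characteristic function of $\Omega$. It has the same image as $\xi$ in $J_{j+1}(\Pi_v)$, so its image in $J_j(\Pi_v)$ is nonzero. By the induction hypothesis there is $\xi'$ with
\begin{equation*}
0\neq\Lambda_j(\xi_\Omega\otimes\xi')=\sum_{\eta\in F^m\cap\Omega}\Lambda_{j,\eta}(\xi\otimes\xi').
\end{equation*}
Choose $\eta$ giving a nonzero term. By the choice of $\Omega$, we have $\Pi(\gamma_\eta)(\xi\otimes\xi')=\xi\otimes\xi''$ for some $\xi''\in\Pi^v$. Then $\Lambda_{j+1}(\xi\otimes\xi'')\neq0$, which is $(*)$ for $j+1$. \qed

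\section{Proof of Lemma~\ref{lem:local}}\label{sec:local}

We work on the Kazhdan--Patterson cover of $GL_{2k}(F_v)$. The computation below concerns semi-Whittaker functionals of spherical representations. These were studied for theta representations by Cai \cite{C}, and wavefront sets of general representations of these covers are studied by Gao, Wang and Zou \cite{G-W-Z}.

A genuine character $\omega$ of the center of the covering torus is \emph{exceptional} for a standard Levi subgroup $M$ if $\omega_\alpha=|\cdot|_v$ for all simple roots $\alpha$ of $M$. The corresponding principal series of the cover of $M$ has a unique irreducible quotient $\Theta_M$, which is called exceptional. For unramified $\omega$ and $v\nmid n$ we use the following facts.
\begin{enumerate}[label=(T\arabic*)]
\item The Jacquet modules of $\Theta_M$ are exceptional. In its normalized Jacquet module along the Borel subgroup, $\omega_\alpha=|\cdot|_v^{-1}$ for all simple roots of $M$. The representation $\Theta_M$ is generic if and only if all blocks of $M$ have size at most $n$. See \cite[\S\S I.2, I.3]{K-P} and \cite{C}.
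\item Every genuine irreducible spherical representation is induced from some $\Theta_M$. To see this, divide its Satake parameters into pairwise unlinked segments, and let $\Theta_M$ be the corresponding exceptional representation. The induced representation is spherical, and it is irreducible by the Zelevinsky classification for these covers \cite{K-L-Z}.
\item A parabolically induced representation is generic if and only if the inducing representation is generic \cite{Ban}.
\end{enumerate}

The product of $SL_{2k}^{(n)}(F_v)$ with the center has finite index in the cover of $GL_{2k}(F_v)$. So $\Pi_v$ occurs in the restriction of an irreducible genuine representation $\Pi'$ of this cover. This restriction is a finite sum of conjugates of $\Pi_v$ by diagonal matrices. After twisting by a character of the determinant, we may assume that $\Pi'$ is spherical.

The representation $\Pi'$ has a nonzero semi-Whittaker functional of type $(k,k)$. Since $k\geq2$, every diagonal conjugate of $\psi_k$ is conjugate to it by a diagonal matrix of determinant one. Hence $J_k(\Pi')=0$.

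By (T2), $\Pi'$ is induced from some $\Theta_M$. Let $l_1,\dots,l_r$ be the sizes of the blocks of $M$, so that $\sum l_i=2k$. By the geometric lemma and (T1), the Jacquet module of $\Pi'$ along $(2k-j,j)$ has a filtration indexed by the decompositions $j=\sum j_i$ with $0\leq j_i\leq l_i$. The corresponding subquotient is induced from an exceptional representation of the cover of
\begin{equation*}
\prod_iGL_{l_i-j_i}\times\prod_iGL_{j_i}.
\end{equation*}
By (T1) and (T3), it is generic for the factor $GL_j$ if and only if all $j_i\leq n$. It is generic for both factors if and only if, in addition, all $l_i-j_i\leq n$. Twisted Jacquet functors are exact, so we can draw two conclusions.

First take $j=k$. The existence of a semi-Whittaker functional of type $(k,k)$ gives $l_i\leq2n$ for all $i$.

Next take $j=k+1$. A Whittaker functional for the factor $GL_{k+1}$ of this Jacquet module is in particular $(U_k,\psi_k)$-equivariant, so it must be zero. Therefore $k+1$ cannot be written as $\sum j_i$ with $0\leq j_i\leq\min(l_i,n)$. This means that
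\begin{equation*}
\sum_i\min(l_i,n)\leq k=\sum_i\frac{l_i}{2}.
\end{equation*}
For $0<l_i\leq2n$ we have $\min(l_i,n)\geq l_i/2$, with equality only if $l_i=2n$. Hence all $l_i=2n$, and $k=rn$. If $k=n$, then $r=1$ and $\Pi'$ is itself exceptional, and the last assertion of the lemma follows from (T1). \qed

\end{document}
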